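\documentclass[onecolumn]{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[numbers]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hil}{\mathcal{H}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{An Individual Multiplicative Ergodic Theorem\\ for von Neumann Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\begin{quotation}
The multiplicative ergodic theorem describes how each vector grows under a stationary product of matrices. Bowen, Hayes, and Lin proved a mean version of this theorem for invertible operators in a von Neumann algebra with a trace. They conjectured that the convergence is almost uniform, and that the limit determines the growth rates of all vectors in an essentially dense subspace. We prove both conjectures. Our theorem needs only a first logarithmic moment, and the operators may be unbounded and non-invertible. The proof rests on a maximal inequality for the Fuglede-Kadison volumes by which Kargin defined Lyapunov exponents of free operators. For powers of one operator, it upgrades the limit theorem of Haagerup and Schultz to almost uniform convergence. To illustrate the moment condition, we construct operators affiliated with the hyperfinite $\mathrm{II}_1$ factor that have all logarithmic moments of order less than one and satisfy $AB-BA=1$. This answers a question of Kadison and Liu.
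\end{quotation}

\section{Introduction}

Consider a linear system whose state is multiplied at time $n$ by an operator $X_n$, so that an initial state $\xi$ becomes $\Pi_n\xi$, where $\Pi_n=X_n\cdots X_1$. If the $X_n$ form a stationary sequence of matrices and $\log^+\|X_1\|$ is integrable, then two statements describe the system at large times. First, the matrices $|\Pi_n|^{1/n}=(\Pi_n^*\Pi_n)^{1/2n}$ converge almost surely to a limit $\Lambda$. Second, every vector has the same exponential growth rate under $\Pi_n$ as under $\Lambda^n$. The logarithms of the eigenvalues of $\Lambda$ are the \emph{Lyapunov exponents}.

This is the multiplicative ergodic theorem of Oseledec \citep{oseledec}, which followed the work of Furstenberg and Kesten \citep{fk60} on the largest exponent. Raghunathan \citep{raghunathan} derived it from the subadditive ergodic theorem, and Ruelle \citep{ruelle} extended it to compact operators on a Hilbert space. Their arguments use the gaps between distinct exponents.

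In a von Neumann algebra with a trace $\tau$ there may be no gaps. For instance, the exponents of free operators, which Kargin defined and computed in \citep{kargin}, typically fill an interval. Two limit theorems are known in this setting. Haagerup and Schultz \citep{hs09} proved that $|X^n|^{1/n}$ converges in the strong operator topology for every bounded $X$ in a $\mathrm{II}_1$ factor. Bowen, Hayes, and Lin \citep{bhl} considered stationary sequences of invertible operators in a semifinite algebra with $\E\|\log|X_1|\|_{2}<\infty$. Using the theorem of Karlsson and Margulis \citep{km}, they showed that almost surely $n^{-1}\log|\Pi_n|$ converges in $L^2(\tau)$ to an operator $h$.

From the point of view of the trace these are mean theorems. At time $n$ they allow an exceptional subspace of small dimension, and this subspace can move with $n$. Some exception is necessary, since in general neither norm convergence nor the statement about every vector survives. Bowen, Hayes, and Lin conjectured that the exceptional subspace can be kept fixed. One of their conjectures says that, for a finite trace, the convergence is \emph{almost uniform}: for every $\varepsilon>0$ there is a projection $p$ such that
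\begin{equation}
\tau(1-p)<\varepsilon\quad\text{and}\quad\left\|\left(n^{-1}\log|\Pi_n|-h\right)p\right\|\rightarrow0. \label{conj_au}
\end{equation}
The other says that
\begin{equation}
\lim_{n\rightarrow\infty}n^{-1}\log\|\Pi_n\xi\|=\lim_{n\rightarrow\infty}n^{-1}\log\|e^{nh}\xi\| \label{conj_growth}
\end{equation}
for all non-zero $\xi$ in an \emph{essentially dense} subspace, that is, a subspace which contains ranges of projections $p$ with arbitrarily small $\tau(1-p)$. They obtained (\ref{conj_growth}) with a lower limit on the left.

The purpose of this paper is to prove both conjectures, for finite and infinite traces alike (Theorem \ref{theorem_bhl}). We deduce them from a more general result (Theorem \ref{theorem_main}). For a finite trace, it says that the single assumption
\begin{equation*}
\E\,\tau\left(\log^+|X_1|\right)<\infty
\end{equation*}
implies that $|\Pi_n|^{1/n}$ converges almost uniformly and that the limit determines growth rates on an essentially dense subspace. The proof uses none of the multiplicative limit theorems mentioned above.

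The main idea comes from \citep{kargin}. There, exterior powers are replaced by the Fuglede-Kadison determinant $\det(\Pi_nP)$, where $P$ is a projection of dimension $t$. The growth rate $F(t)$ of this volume plays the role of a sum of exponents, and the derivative $F'(t)$ plays the role of a single exponent. Kargin takes $P$ free of the operators. We have no freeness, and we let the product itself select the projections. Namely, for a stationary sequence $Y(S^j\omega)$ we run the recursion
\begin{equation}
R_0=1,\qquad R_{N+1}(\omega)=\max\left\{1,\left|R_N(S\omega)Y(\omega)\right|\right\}, \label{recursion}
\end{equation}
where the maximum is understood in the sense of functional calculus. On the subspace where $R_N=1$, all of the first $N$ products are contractions. On its orthogonal complement, $Y$ must on average expand volume at least as fast as $\det R_N$ grows. If $Y$ is a long product normalized by the rate $s$, this forces the dimension of the complement to be at most about the point $t$ at which $F'(t)=s$. In this way we find one subspace, of nearly the largest possible dimension, which is controlled at all times.

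For scalars, (\ref{recursion}) is the exponential of the recursion in Garsia's proof of the maximal ergodic theorem \citep{garsia}. Our passage from finitely many times to all times follows Yeadon \citep{yeadon}. Individual theorems for non-commutative \emph{additive} averages were proved in \citep{lance}, \citep{yeadon}, and \citep{junge_xu}. It may be surprising that one moment suffices in our theorem, since Hong and Ricard \citep{hong_ricard} showed that additive averages need not converge almost uniformly in $L^p$ for $p<2$.

As a by-product, we answer a question of Kadison and Liu \citep{kadison_liu}, who asked whether the Heisenberg relation $AB-BA=1$ can hold for operators affiliated with a $\mathrm{II}_1$ factor. It cannot if one of the operators is self-adjoint, or if $\log^+|A|$ and $\log^+|B|$ are integrable, while the identity is known to be a sum of two commutators (see \citep{kadison_liu}, \citep{bsz}, and \citep{klt}). We construct a solution for which $\log^+|A|$ and $\log^+|B|$ have all moments of order less than one, and we show that the ergodic theorem fails for $BA$. The construction uses Elek's idea of tiling an amenable algebra by almost invariant subspaces and taking a limit in the rank metric \citep{elek}. The bare existence of $A$ and $B$ is close to his results, although we have not seen this consequence drawn.

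The paper proceeds as follows. Section \ref{section_maximal} introduces the determinants and proves the maximal inequality. Section \ref{section_limit} defines the Lyapunov exponents and proves the main theorem. Section \ref{section_example} gives the example with the Heisenberg relation. Section \ref{section_relation} derives the two conjectures and the extension of the Haagerup-Schultz theorem. Section \ref{section_conclusion} returns to free operators.

\section{A maximal inequality for the Fuglede-Kadison determinant\label{section_maximal}}

Let $\M$ be a von Neumann algebra on a separable Hilbert space $\Hil$, with a faithful normal semifinite trace $\tau$. A closed densely defined operator $Y$ affiliated with $\M$ is called $\tau$-measurable if $\tau(1_{(a,\infty)}(|Y|))<\infty$ for some $a$. These operators form a $*$-algebra, in which sums and products are understood as closures. This algebra is complete, and its operations are continuous, in the topology of convergence in measure \citep{nelson}. Below, an \emph{operator} is an element of this algebra, and all projections belong to $\M$. We write $\rank Y$ for the trace of the support of $Y$.

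The singular numbers of $Y$ are
\begin{equation*}
\mu_u(Y)=\inf\left\{\|Yp\|:\tau(1-p)\leq u\right\},\qquad u>0.
\end{equation*}
We use the following facts from Section 2 of \citep{fack_kosaki}. We have $\mu_u(Y)>a$ if and only if $u<\tau(1_{(a,\infty)}(|Y|))$. Also, $\mu_u(Y^*)=\mu_u(Y)$, and $Y^*Y\leq Z^*Z$ implies $\mu_u(Y)\leq\mu_u(Z)$. Finally, with the convention $\mu_0(Y)=\|Y\|$,
\begin{equation*}
\mu_{u+v}(Y+Z)\leq\mu_u(Y)+\mu_v(Z),\qquad\mu_{u+v}(YZ)\leq\mu_u(Y)\mu_v(Z).
\end{equation*}

\begin{definition}
For $t\geq0$, let
\begin{equation*}
K_t(Y)=\int_0^t\log^+\mu_u(Y)\,du,\qquad D_t(Y)=\int_0^t\log\mu_u(Y)\,du.
\end{equation*}
The second quantity is defined when $K_1(Y)<\infty$, and it takes values in $[-\infty,\infty)$.
\end{definition}

The function $D_t(Y)$ is concave in $t$, and $K_t(Y)=\max_{u\leq t}D_u(Y)$. If $\tau(P)=t$ and $Y$ is injective on the range of $P$, then $D_t(YP)$ is the logarithm of the extended Fuglede-Kadison determinant $\det(YP)$ used in \citep{kargin}. We always have $D_t(YP)\leq D_t(Y)$, with equality when $P$ has the form $1_{(a,\infty)}(|Y|)$. Thus $D_t(Y)$ measures the largest expansion of a $t$-dimensional volume.

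\begin{example}
Bounded operators with the usual trace
\end{example}

If $\M=B(\Hil)$, then $D_k(Y)=\log\|\wedge^kY\|$ for integer $k$, and $K_1(Y)=\log^+\|Y\|$.

\begin{example}
Finite trace
\end{example}

If $\tau(1)=1$, then $D_1(Y)$ is the logarithm of the usual Fuglede-Kadison determinant, and $K_1(Y)=\tau(\log^+|Y|)$. For $t>1$ we have $D_t(Y)=-\infty$.

\begin{proposition}
\label{prop_horn}If $K_1(Y)$ and $K_1(Z)$ are finite, then so is $K_1(YZ)$, and
\begin{equation*}
D_t(YZ)\leq D_t(Y)+D_t(Z),\qquad K_t(YZ)\leq K_t(Y)+K_t(Z).
\end{equation*}
\end{proposition}

\textbf{Proof:} Finiteness follows from $\mu_{2u}(YZ)\leq\mu_u(Y)\mu_u(Z)$. For bounded operators the first inequality is contained in Theorem 4.2 of \citep{fack_kosaki}. In general, let $0<\delta<t$. Cutting off by spectral projections, we find bounded $Y'$ and $Z'$ whose singular numbers do not exceed those of $Y$ and $Z$, and such that $\rank(YZ-Y'Z')\leq\delta$. Then
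\begin{equation*}
\int_\delta^t\log\mu_u(YZ)\,du\leq D_{t-\delta}(Y'Z')\leq D_{t-\delta}(Y)+D_{t-\delta}(Z),
\end{equation*}
and we let $\delta\rightarrow0$. The second inequality follows by taking maxima. QED.

\bigskip

Let $(\Omega,\Prob)$ be a probability space. A \emph{random operator} is a map $\omega\mapsto Y(\omega)$ such that $(1+|Y|)^{-1}$ and the partial isometry in the polar decomposition of $Y$ are weakly measurable. Algebraic operations, Borel functional calculus, and strong limits of bounded sequences preserve measurability. We call $Y$ \emph{log-integrable} if $\E K_1(Y)<\infty$. In this case $\E K_t(Y)<\infty$ for every $t$.

\begin{proposition}
\label{prop_maximal}Let $S$ be a measure-preserving map of $\Omega$, let $Y$ be log-integrable, and let $Y_m(\omega)=Y(S^{m-1}\omega)\cdots Y(\omega)$. There are random projections $e_1,e_2,\ldots$ such that
\begin{equation}
\|Y_m(1-e_N)\|\leq1\quad\text{for }1\leq m\leq N, \label{contraction}
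\end{equation}
and such that for all $T>0$ and $M\geq1$,
\begin{equation}
\sum_{N=1}^M\E D_{u_N}(Y)\geq\E K_T(Y_M),\quad\text{where }u_N=\min\{T,\tau(e_N)\}. \label{maximal}
\end{equation}
\end{proposition}

\textbf{Proof:} Define $R_N$ by (\ref{recursion}), and let $e_N=1_{(1,\infty)}(R_N)$. Write $R_N'(\omega)=R_N(S\omega)$. We have $R_{N+1}^2\geq1$ and $R_{N+1}^2\geq Y^*(R_N')^2Y$. By induction,
\begin{equation}
R_N^2\geq Y_m^*Y_m\quad\text{for }0\leq m\leq N, \label{domination}
\end{equation}
where $Y_0=1$. Since $R_N(1-e_N)=1-e_N$, this gives (\ref{contraction}).

The number $\mu_u(R_N'Y)$ exceeds $1$ exactly when $u<\tau(e_{N+1})$, and for these $u$ it equals $\mu_u(R_{N+1})$. Hence, by Proposition \ref{prop_horn},
\begin{equation*}
K_T(R_{N+1})=D_{u_{N+1}}(R_N'Y)\leq K_T(R_N')+D_{u_{N+1}}(Y).
\end{equation*}
Since $D_{u_{N+1}}(Y)\leq K_T(Y)$ and $K_T\geq0$, induction shows that all terms are integrable. Take expectations, use $\E K_T(R_N')=\E K_T(R_N)$, and sum over $N$. We find that the left side of (\ref{maximal}) is at least $\E K_T(R_M)$. By (\ref{domination}), $K_T(R_M)\geq K_T(Y_M)$. QED.

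\bigskip

The function $\max\{1,x\}$ is not operator monotone, so the projections $e_N$ need not increase. The next lemma, in which nothing is random, removes this difficulty.

\begin{lemma}
\label{lemma_weak}Suppose that operators $Y_m$ and projections $e_N$ satisfy (\ref{contraction}), and that $\liminf\tau(e_N)\leq T$. Then for every $\eta\in(0,1)$ there is a projection $p$ such that $\tau(1-p)\leq T/(1-\eta)$ and $\|Y_mp\|\leq1/\eta$ for all $m$.
\end{lemma}

\textbf{Proof:} Let $y$ be a weak limit point of $1-e_N$ along a subsequence which realizes the lower limit. Then $0\leq y\leq1$, and $\tau(1-y)\leq T$ because $\tau$ is weakly lower semicontinuous. The graph of $Y_m$ is weakly closed, so (\ref{contraction}) gives $\|Y_my\|\leq1$. Take $p=1_{(\eta,1]}(y)$. Then $(1-\eta)(1-p)\leq1-y$, and $p=yb$ with $\|b\|\leq1/\eta$. QED.

\bigskip

The simplest consequence is a weak type inequality for powers.

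\begin{corollary}
Let $\tau(1)=1$ and $\tau(\log^+|X|)<\infty$. For every $\lambda>0$ there is a projection $p$ such that
\begin{equation*}
\tau(1-p)\leq\frac2\lambda\,\tau(\log^+|X|)\quad\text{and}\quad\|X^np\|\leq2e^{\lambda n}\text{ for all }n.
\end{equation*}
\end{corollary}

\textbf{Proof:} Apply Proposition \ref{prop_maximal} to the non-random operator $Y=e^{-\lambda}X$, with $T=1$. Since $D_u(Y)\leq\tau(\log^+|X|)-\lambda u$, we get $\liminf\tau(e_N)\leq\tau(\log^+|X|)/\lambda$. Now use Lemma \ref{lemma_weak} with $\eta=1/2$. QED.

\section{Lyapunov exponents and the limit operator\label{section_limit}}

Let $\theta$ be an ergodic measure-preserving map of $\Omega$, not necessarily invertible. Let $X$ be a log-integrable random operator, and let
\begin{equation*}
\Pi_n(\omega)=X(\theta^{n-1}\omega)\cdots X(\theta\omega)X(\omega).
\end{equation*}

\begin{definition}
The \emph{integrated Lyapunov exponent} of $X$ is
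\begin{equation*}
F(t)=\lim_{n\rightarrow\infty}\frac1nD_t(\Pi_n)=\inf_n\frac1n\E D_t(\Pi_n).
\end{equation*}
\end{definition}

By Proposition \ref{prop_horn} and Kingman's theorem \citep{kingman}, the limit exists almost surely in $[-\infty,\infty)$ and equals the infimum. The function $F$ is concave and $F(0)=0$. Let $t_0=\sup\{t:F(t)>-\infty\}$. Following the terminology of \citep{kargin}, we define the \emph{marginal Lyapunov exponent} $f(t)$, $t>0$, as the right derivative of $F$ for $t<t_0$, and as $-\infty$ for $t\geq t_0$. It is non-increasing and right-continuous, and $f(t)\leq F(t)/t$. Let
\begin{equation*}
\kappa=\lim_{t\rightarrow\infty}f(t)\in[-\infty,\infty).
\end{equation*}
We call a function $\varphi$ on $[0,\infty)$ \emph{admissible} if it is continuous, is constant on $[0,e^\kappa]$, and grows at most polynomially.

\begin{theorem}
\label{theorem_main}Suppose that $X$ is log-integrable. There is a random operator $\Lambda\geq e^\kappa$ with $\mu_t(\Lambda)=e^{f(t)}$, such that the following holds for almost every $\omega$.

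(a) For every $\varepsilon>0$ there is a projection $p$ with $\tau(1-p)<\varepsilon$ such that, for every admissible $\varphi$,
\begin{equation*}
\left\|\left(\varphi(|\Pi_n|^{1/n})-\varphi(\Lambda)\right)p\right\|\rightarrow0.
\end{equation*}

(b) There is an essentially dense subspace, contained in the domains of all $\Pi_n$ and $\Lambda^n$, whose non-zero vectors $\xi$ satisfy
\begin{equation*}
\lim_{n\rightarrow\infty}\max\left\{\|\Pi_n\xi\|^{1/n},e^\kappa\right\}=\lim_{n\rightarrow\infty}\|\Lambda^n\xi\|^{1/n}.
\end{equation*}

(c) For $s>\kappa$, the projections $P_s=1_{[0,e^s]}(\Lambda)$ satisfy
\begin{equation*}
X(\omega)P_s(\omega)=P_s(\theta\omega)X(\omega)P_s(\omega).
\end{equation*}
\end{theorem}

Some comments on the statement come first. If the trace is finite, then $e^\kappa=0$. In this case $|\Pi_n|^{1/n}$ itself converges almost uniformly, and the maximum in (b) can be omitted.

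If $\M=B(\Hil)$, then the assumption is $\E\log^+\|X\|<\infty$, and $\tau(1-p)<1$ forces $p=1$. So we get convergence in norm and a statement about every vector, as in the theorems of Oseledec and Ruelle. This case also shows that the cut-off at $e^\kappa$ is needed. For a unilateral weighted shift whose weights are $1$ and $2$ on alternating blocks of rapidly growing length, $e^\kappa=2$, and the first basis vector has no growth rate.

\bigskip

\textbf{Proof of Theorem \ref{theorem_main}:} We divide the argument into lemmas. First we find large subspaces on which the growth is slow and use them to construct $\Lambda$. Then we apply the same result to the inverse of a quotient, which controls the remaining directions.

For $s>\kappa$, let $\nu(s)$ be the length of the bounded interval $\{t:f(t)>s\}$. The function $\nu$ is right-continuous and tends to zero at infinity. We call $s>\kappa$ \emph{regular} if $f(t)<s$ for all $t>\nu(s)$. All but countably many $s>\kappa$ are regular. Write
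\begin{equation*}
Q_s^{(n)}=1_{(e^{ns},\infty)}(|\Pi_n|),\qquad P_s^{(n)}=1-Q_s^{(n)}.
\end{equation*}

\begin{lemma}
\label{lemma_exponents}Almost surely, $n^{-1}\log\mu_u(\Pi_n)\rightarrow f(u)$ for all $u$ outside a non-random countable set, and $\tau(Q_s^{(n)})\rightarrow\nu(s)$ for all regular $s$. Moreover, for every real $s$ and $T>0$,
\begin{equation}
\lim_{n\rightarrow\infty}\frac1n\E K_T(e^{-ns}\Pi_n)=\inf_n\frac1n\E K_T(e^{-ns}\Pi_n)=\int_0^T(f(u)-s)^+du. \label{formula_K}
\end{equation}
\end{lemma}

\textbf{Proof:} Almost surely, the concave functions $n^{-1}D_t(\Pi_n)$ converge to $F(t)$ at all rational $t$. Hence their derivatives converge at every point of $(0,t_0)$ where $F$ is differentiable. If $u>t_0$, choose a rational $t\in(t_0,u)$ and use $\log\mu_u\leq D_t/t$. This proves the first claim. The second follows because $\tau(Q_s^{(n)})$ is the length of $\{u:n^{-1}\log\mu_u(\Pi_n)>s\}$.

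By Kingman's theorem, the first two expressions in (\ref{formula_K}) equal the almost sure limit of
\begin{equation*}
\int_0^T\left(n^{-1}\log\mu_u(\Pi_n)-s\right)^+du.
\end{equation*}
On $[\delta,T]$ we can pass to the limit by bounded convergence. The limit of the integral over $[0,\delta]$ is at most $\E K_\delta(e^{-s}X)$, which tends to zero with $\delta$. QED.

\bigskip

Call a projection $p$ \emph{$s$-slow} at $\omega$ if $\limsup n^{-1}\log\|\Pi_n(\omega)p\|\leq s$. The following lemma is the main step. We do not need, and do not claim, that $p$ depends measurably on $\omega$.

\begin{lemma}
\label{lemma_slow}Suppose that $t>0$, $f(t)<s$, and $\varepsilon>0$. Then almost surely there is an $s$-slow projection $p$ with $\tau(1-p)<t+\varepsilon$.
\end{lemma}

\textbf{Proof:} Choose $\gamma>0$ with $f(t)<s-2\gamma$. Let $T=t+\varepsilon/2$, and choose $T'\in(t,T)$ outside the countable set of Lemma \ref{lemma_exponents}. Let
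\begin{equation*}
\Phi_n=\frac1n\E K_T\left(e^{-n(s-\gamma)}\Pi_n\right),\qquad\Phi=\lim\Phi_n=\inf\Phi_n.
\end{equation*}
Fix $k$ and apply Proposition \ref{prop_maximal} to $S=\theta^k$ and $Y=e^{-k(s-\gamma)}\Pi_k$. The right side of (\ref{maximal}) is then at least $Mk\Phi$.

To bound the left side, consider the event $G_k=\{\log\mu_{T'}(Y)\leq-\gamma k\}$. By Lemma \ref{lemma_exponents}, $\Prob(G_k)\rightarrow1$ as $k\rightarrow\infty$. We always have $D_{u_N}(Y)\leq K_T(Y)$, and on $G_k$ we have
\begin{equation*}
D_T(Y)\leq D_{T'}(Y)-\gamma k(T-T')\leq K_T(Y)-\gamma k(T-T').
\end{equation*}
Therefore (\ref{maximal}) gives
\begin{equation*}
Mk\Phi\leq Mk\Phi_k-\gamma k(T-T')\sum_{N=1}^M\Prob\left(G_k\cap\{\tau(e_N)\geq T\}\right).
\end{equation*}
It follows that for every $M$,
\begin{equation*}
\frac1M\sum_{N=1}^M\Prob\{\tau(e_N)\geq T\}\leq\delta_k:=1-\Prob(G_k)+\frac{\Phi_k-\Phi}{\gamma(T-T')}.
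\end{equation*}
By Fatou's lemma, with probability at least $1-\delta_k$ we have $\tau(e_N)<T$ for infinitely many $N$. On this event Lemma \ref{lemma_weak}, with a sufficiently small $\eta$, provides a projection $p'$ such that
\begin{equation*}
\tau(1-p')<t+\varepsilon,\qquad\|\Pi_{mk}p'\|\leq\eta^{-1}e^{mk(s-\gamma)}\text{ for all }m.
\end{equation*}

Now we treat the times that are not multiples of $k$. For $n=mk+j$ with $0\leq j<k$, write $\Pi_n=Z_n\Pi_{mk}$, where $Z_n=\Pi_j(\theta^{mk}\omega)$. Let $r_n=1_{(e^{\gamma n},\infty)}(|Z_n|)$. The number $\min\{1,\tau(r_n)\}$ is the length of $\{u<1:\log\mu_u(Z_n)>\gamma n\}$. By stationarity,
\begin{equation*}
\E\sum_{n\geq1}\min\{1,\tau(r_n)\}\leq\gamma^{-1}\sum_{j<k}\E K_1(\Pi_j)<\infty.
\end{equation*}
So almost surely $\sum_{n\geq n_0}\tau(r_n)\rightarrow0$ as $n_0\rightarrow\infty$. Let $p$ be the largest subprojection of $p'$ such that $r_n\Pi_{mk}p=0$ for all $n=mk+j\geq n_0$. Then $\tau(p'-p)\leq\sum_{n\geq n_0}\tau(r_n)$, and so $\tau(1-p)<t+\varepsilon$ if $n_0$ is large. For $n\geq n_0$,
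\begin{equation*}
\|\Pi_np\|\leq e^{\gamma n}\|\Pi_{mk}p\|\leq\eta^{-1}e^{\gamma n+mk(s-\gamma)}.
\end{equation*}
Hence $p$ is $s$-slow. Such a projection exists on an event of probability at least $1-\delta_k$ for every $k$, and $\delta_k\rightarrow0$. QED.

\begin{lemma}
\label{lemma_projections}Let $s$ be regular. Almost surely, $Q_s^{(n)}$ converges in $L^2(\tau)$ and strongly to a projection $Q_s$ of trace $\nu(s)$. Let $P_s=1-Q_s$. Almost surely, for every $\varepsilon>0$ there is an $s$-slow projection $p\leq P_s$ with $\tau(P_s-p)<\varepsilon$, and
\begin{equation}
Q_s(\theta\omega)X(\omega)P_s(\omega)=0. \label{invariance}
\end{equation}
\end{lemma}

\textbf{Proof:} Let $\varepsilon$ run through a sequence which tends to zero. Since $s$ is regular, we can choose $s'$ with $f(\nu(s)+\varepsilon/2)<s'<s$. Lemma \ref{lemma_slow} gives an $s'$-slow projection $p$ with $\tau(1-p)<\nu(s)+\varepsilon$. Every $s'$-slow projection satisfies
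\begin{equation}
\|Q_s^{(n)}p\|\leq e^{-ns}\|\Pi_np\|\rightarrow0. \label{orthogonal}
\end{equation}
Next,
\begin{equation*}
\|Q_s^{(n)}-(1-p)\|_2^2=\tau(1-p)-\tau(Q_s^{(n)})+2\tau(Q_s^{(n)}p).
\end{equation*}
The last term is at most $2\tau(Q_s^{(n)})\|Q_s^{(n)}p\|$, so the upper limit of this expression is less than $\varepsilon$. Thus $Q_s^{(n)}$ is a Cauchy sequence in $L^2(\tau)$. Its limit is a projection $Q_s$ of trace $\nu(s)$. The convergence is also strong, since the sequence is bounded in norm. In particular, $Q_s$ is measurable in $\omega$. By (\ref{orthogonal}), $p\leq P_s$, and hence $\tau(P_s-p)=\tau(1-p)-\nu(s)<\varepsilon$.

To prove (\ref{invariance}), let $r=1_{(\eta,\infty)}(|(X(\omega)p)^*|)$ with $\eta>0$. By the polar decomposition, $r=X(\omega)pb$ for a bounded $b$. Then $\Pi_n(\theta\omega)r=\Pi_{n+1}(\omega)pb$, so $r$ is $s'$-slow at $\theta\omega$. By (\ref{orthogonal}), $Q_s(\theta\omega)r=0$. Letting $\eta\rightarrow0$, we get $Q_s(\theta\omega)X(\omega)p=0$. Therefore the operator in (\ref{invariance}) has rank less than $\varepsilon$, for every $\varepsilon$. QED.

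\bigskip

In the next two lemmas we fix a regular $s$ with $\nu=\nu(s)>0$. We abbreviate $P=P_s(\omega)$, $Q=Q_s(\omega)$, $P^{[n]}=P_s(\theta^n\omega)$, and $Q^{[n]}=Q_s(\theta^n\omega)$. By (\ref{invariance}), $Q^{[n]}\Pi_nP=0$. Define the \emph{quotient}
\begin{equation*}
\bar X=Q^{[1]}X=Q^{[1]}XQ.
\end{equation*}
It is log-integrable, and its products are $\bar\Pi_n=Q^{[n]}\Pi_n$. Let $\bar F$ and $\bar f$ be its Lyapunov exponents.

\begin{lemma}
\label{lemma_quotient}We have $\bar f=f$ on $(0,\nu)$.
\end{lemma}

\textbf{Proof:} Clearly $\bar f\leq f$. For $0<\eta\leq1$, consider the random operator $(\eta P^{[1]}+Q^{[1]})X(\eta P+Q)^{-1}$. Its products are
\begin{equation*}
\Pi_n^\eta=(\eta P^{[n]}+Q^{[n]})\Pi_n(\eta P+Q)^{-1}=\Pi_nP+\bar\Pi_n+\eta P^{[n]}\Pi_nQ.
\end{equation*}
Their singular numbers differ from those of $\Pi_n$ by a factor of at most $1/\eta$, so the marginal exponent is again $f$. By (\ref{formula_K}), for all $n$ and $\eta$,
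\begin{equation*}
\int_0^\nu(f-s)^+du\leq\frac1n\E K_\nu(e^{-ns}\Pi_n^\eta).
\end{equation*}
Let $\eta\rightarrow0$ with $n$ fixed. We have $\mu_u(\Pi_n^\eta)\leq3\mu_{u/3}(\Pi_n)$, and $\limsup\mu_u(\Pi_n^\eta)\leq\mu_u(\Pi_nP+\bar\Pi_n)$ at every point where the right side is continuous in $u$. By Fatou's lemma, the inequality persists for $\eta=0$.

The operators $\Pi_nP$ and $\bar\Pi_n$ have orthogonal supports and orthogonal ranges. Hence the distribution function of the singular numbers of their sum is the sum of their distribution functions, and
\begin{equation*}
\int_0^\nu(f-s)^+du\leq\frac1n\E K_\nu(e^{-ns}\Pi_nP)+\frac1n\E K_\nu(e^{-ns}\bar\Pi_n).
\end{equation*}
The operators $\Pi_nP$ are the products for the random operator $XP$. Its marginal exponent is at most $s$, because $\mu_\varepsilon(\Pi_nP)\leq\|\Pi_np\|$ for the projection $p$ in Lemma \ref{lemma_projections}. By (\ref{formula_K}), the first term on the right tends to zero and the second tends to $\int_0^\nu(\bar f-s)^+du$. These integrals are finite, $\bar f\leq f$, and $f>s$ on $(0,\nu)$. Therefore $\bar f=f$ almost everywhere on $(0,\nu)$, and everywhere by right-continuity. QED.

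\bigskip

Call a projection $q$ \emph{$s$-fast} at $\omega$ if $q=\Pi_n(\omega)^*W_n$ for some operators $W_n$ with $\limsup n^{-1}\log\|W_n\|\leq-s$.

\begin{lemma}
\label{lemma_fast}Almost surely, for every $\varepsilon>0$ there is an $s$-fast projection $q\leq Q_s$ with $\tau(Q_s-q)<\varepsilon$.
\end{lemma}

\textbf{Proof:} For $t<\nu$, Lemma \ref{lemma_quotient} gives $\E D_t(\bar X)\geq\bar F(t)\geq t\bar f(t)\geq ts$. By monotone convergence,
\begin{equation}
\E\int_0^\nu\log^+\frac1{\mu_u(\bar X)}\,du\leq\E K_\nu(X)+\nu|s|<\infty. \label{inverse_moment}
\end{equation}
In particular, almost surely $\rank\bar X=\nu$. So the support of $\bar X$ is $Q$, and its range projection is $Q^{[1]}$. These projections have finite trace, and therefore the inverse of $\bar X$, extended by zero on the range of $P^{[1]}$, is $\tau$-measurable. Let $\hat X$ be the adjoint of this inverse, and let $\hat\Pi_n$ be its products. Then $\hat\Pi_n$ is the adjoint of the inverse of $\bar\Pi_n$. Hence
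\begin{equation*}
\Pi_n^*\hat\Pi_n=\Pi_n^*Q^{[n]}\hat\Pi_n=\bar\Pi_n^*\hat\Pi_n=Q.
\end{equation*}
Also, $\mu_u(\hat\Pi_n)=1/\mu_{\nu-u}(\bar\Pi_n)$ for almost every $u<\nu$, and $\mu_u(\hat\Pi_n)=0$ for $u\geq\nu$.

By (\ref{inverse_moment}), $\hat X$ is log-integrable. By Lemmas \ref{lemma_exponents} and \ref{lemma_quotient}, its marginal exponent equals $-f(\nu-u)<-s$ for almost every $u<\nu$. Being monotone, it is less than $-s$ for every $u>0$. Lemma \ref{lemma_slow}, applied to $\hat X$, gives a projection $r$ such that $\tau(1-r)<\varepsilon$ and $\limsup n^{-1}\log\|\hat\Pi_nr\|\leq-s$. Take $q=r\wedge Q$ and $W_n=\hat\Pi_nq$. QED.

\bigskip

If $\nu(s)=0$, then Lemma \ref{lemma_fast} holds with $q=0$.

We can now finish the proof of the theorem. Fix a countable dense set $\Sigma$ of regular points in $(\kappa,\infty)$, and an $\omega$ for which the lemmas hold for all $s\in\Sigma$. The projections $Q_s$ decrease in $s$, and $\tau(Q_s)=\nu(s)$ is right-continuous and vanishes at infinity. So there is a unique operator $\Lambda\geq e^\kappa$ such that $1_{(e^s,\infty)}(\Lambda)=Q_s$ for $s\in\Sigma$. It satisfies $\mu_t(\Lambda)=e^{f(t)}$. For $s\in\Sigma$, claim (c) is (\ref{invariance}). For other $s$ it follows by approximation from above, since the projections converge in trace.

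Let $\varepsilon>0$. For each $s\in\Sigma$, choose an $s$-slow $p_s\leq P_s$ and an $s$-fast $q_s\leq Q_s$. Choose also $s_0\in\Sigma$, and for each $n$ a projection on whose range $\Pi_n$ is bounded. Let $p$ be the infimum of the latter projections, of $P_{s_0}$, and of all $p_s+q_s$. We can make these countably many choices so that $\tau(1-p)<\varepsilon$. By construction,
\begin{equation}
P_sp=p_sp\quad\text{and}\quad Q_sp=q_sp\quad\text{for all }s\in\Sigma. \label{good_projection}
\end{equation}
In particular, $p$ is $s_0$-slow. If $s<\sigma$ are in $\Sigma$ and $q_\sigma=\Pi_n^*W_n$, then
\begin{equation}
\|Q_\sigma^{(n)}P_sp\|\leq e^{-n\sigma}\|\Pi_np_s\|\rightarrow0,\qquad\|P_s^{(n)}Q_\sigma p\|\leq e^{ns}\|W_n\|\rightarrow0. \label{two_sides}
\end{equation}

Consider (a), first for an admissible $\varphi$ which is constant near infinity. Given $\eta>0$, choose $s_1<\cdots<s_m$ in $\Sigma$ so that $\varphi$ oscillates by at most $\eta$ on each of the $m+1$ closed intervals into which the points $e^{s_i}$ divide $[0,\infty)$. Let $c_0,\ldots,c_m$ be values of $\varphi$ on these intervals. Let
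\begin{equation*}
\Delta_0=P_{s_1},\qquad\Delta_i=P_{s_{i+1}}-P_{s_i}=Q_{s_i}-Q_{s_{i+1}}\ \ (0<i<m),\qquad\Delta_m=Q_{s_m},
\end{equation*}
and define $\Delta_i^{(n)}$ in the same way from $P_s^{(n)}$ and $Q_s^{(n)}$. Up to an error of norm at most $2\eta$, the operator $\varphi(|\Pi_n|^{1/n})-\varphi(\Lambda)$ equals
\begin{equation*}
\sum_{i,j}(c_j-c_i)\Delta_j^{(n)}\Delta_i.
\end{equation*}
The terms with $j=i$ vanish. The terms with $j=i+1$ have orthogonal supports and orthogonal ranges, so their sum has norm at most $2\eta$. The same is true for $j=i-1$. If $|i-j|\geq2$, then $\|\Delta_j^{(n)}\Delta_ip\|\rightarrow0$ by (\ref{two_sides}). Hence the upper limit of the norm in (a) is at most $6\eta$, and $\eta$ is arbitrary.

A general admissible function is the sum of a function of this kind and an admissible function $\psi$ which vanishes on $[0,e^\sigma]$ for some $\sigma>s_0$. We have $\psi(\Lambda)p=0$, and for large $n$,
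\begin{equation*}
\|\psi(|\Pi_n|^{1/n})p\|\leq\sup_{x\geq e^\sigma}\frac{|\psi(x)|}{x^n}\,\|\Pi_np\|\leq Ce^{-n\sigma}\|\Pi_np\|\rightarrow0.
\end{equation*}
This proves (a).

Consider (b). The limit on its right side is the maximum of the support of the spectral measure of $\Lambda$ at $\xi$. It equals $\inf\{e^s:s\in\Sigma,\ Q_s\xi=0\}$. For any $\xi$ in the domains of all $\Pi_n$, we have $\|\Pi_n\xi\|\geq e^{ns}\|Q_s^{(n)}\xi\|$. So, by strong convergence,
\begin{equation}
Q_s\xi\neq0\quad\text{implies}\quad\liminf\|\Pi_n\xi\|^{1/n}\geq e^s. \label{lower_bound}
\end{equation}
If $\xi\in p\Hil$ and $Q_s\xi=0$, then $\xi\in p_s\Hil$ by (\ref{good_projection}), and so $\limsup\|\Pi_n\xi\|^{1/n}\leq e^s$. Thus the formula in (b) holds on $p\Hil$. Finally, let $p^{(j)}$ be the projection constructed for $\varepsilon=2^{-j}$. The ranges of $\bigwedge_{j\geq J}p^{(j)}$ increase with $J$, and their union is the required subspace. QED.

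\section{Example\label{section_example}}

Let us look at what can happen just outside the range of the theorem. Let $\mathcal R=\bigotimes_{k\geq1}M_4(\mathbb C)$ be the hyperfinite $\mathrm{II}_1$ factor, with $\tau(1)=1$.

\begin{proposition}
\label{prop_heisenberg}There are operators $A$ and $B$ affiliated with $\mathcal R$ such that
\begin{equation*}
AB-BA=1,
\end{equation*}
and such that $\log^+|A|$, $\log^+|B|$, and $\log^+|BA|$ have finite moments of every order $\beta\in(0,1)$. For the powers of $X=BA$, there is no operator $\Lambda$ for which claim (b) of Theorem \ref{theorem_main} holds.
\end{proposition}

\textbf{Remark:} Every $\mathrm{II}_1$ factor contains $\mathcal R$, so the Heisenberg relation has a solution over each of them. The range of $\beta$ is optimal, by a known argument (see \citep{bsz} and \citep{klt}). Indeed, for $\beta=1$ the operators $AB$ and $BA$ would have the same Brown measure \citep{hs07}, and this probability measure would be invariant under translation by $1$.

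\bigskip

\textbf{Proof of Proposition \ref{prop_heisenberg}:} Consider the Weyl algebra, with generators $x$ and $y$ and the relation $yx-xy=1$. The monomials $x^iy^j$ form its basis. A word with $i$ letters $x$ and $j$ letters $y$ equals
\begin{equation}
\sum_{m\geq0}r_m\,x^{i-m}y^{j-m},\qquad r_0=1,\quad0\leq r_m\leq(ij)^m. \label{ordering}
\end{equation}
Here $r_m$ counts the ways to choose $m$ disjoint pairs in the word, each of which consists of a $y$ and an $x$ to its right.

Let $N=2^k$, let $V_k$ be the span of $x^iy^j$ with $i,j<N$, and let $V_k^\circ$ be the span of those with $i,j<N-1$. Using binary expansions $i=\sum i_l2^l$ and $j=\sum j_l2^l$, define
\begin{equation*}
w_{ij}=\left(x^{i_0}y^{j_0}\right)\left(x^{2i_1}y^{2j_1}\right)\left(x^{4i_2}y^{4j_2}\right)\cdots.
\end{equation*}
By (\ref{ordering}), the words $w_{ij}$ with $i,j<N$ form a basis of $V_k$. We declare this basis orthonormal. Then the map
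\begin{equation*}
v\otimes e_{ab}\mapsto v\,x^{Na}y^{Nb},\qquad a,b\in\{0,1\},
\end{equation*}
is a unitary from $V_k\otimes\mathbb C^4$ onto $V_{k+1}$. It identifies the operators on $V_k$ with the first $k$ tensor factors of $\mathcal R$.

Let $A_k$ and $B_k$ act on $V_k$ by left multiplication by $y$ and $x$, respectively, followed by deletion of the monomials that lie outside $V_k$. If $v\in V_k^\circ$, then $xv$, $yv$, $xyv$, and $yxv$ belong to $V_k$. Therefore $A_kB_k-B_kA_k=1$ on $V_k^\circ$. Since left and right multiplications commute, we also have $A_{k+1}=A_k\otimes1$ and $B_{k+1}=B_k\otimes1$ on $V_k^\circ\otimes\mathbb C^4$. Thus each of the elements
\begin{equation*}
A_kB_k-B_kA_k-1,\qquad A_{k+1}-A_k,\qquad B_{k+1}-B_k
\end{equation*}
of $\mathcal R$ has rank at most $2/N$. It follows that $A_k$ and $B_k$ converge in measure to operators $A$ and $B$ with $AB-BA=1$, and that $A-A_k$ and $B-B_k$ have rank at most $4/N$. The kernel of $B_k$ has trace $1/N$, so $B$ is injective.

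Next, we estimate the norms. In the monomial basis, the matrices of $A_k$ and $B_k$ have norm at most $N$. Let $U$ be the matrix that expresses the words $w_{ij}$ through the monomials, and let $L$ be the diagonal matrix with entries $(3N^2)^i$. By (\ref{ordering}), $LUL^{-1}-1$ is a sum over $m\geq1$ of weighted shifts of norm at most $3^{-m}$. Its norm is at most $1/2$, and so $\|U^{\pm1}\|\leq2(3N^2)^N$. Consequently,
\begin{equation*}
\mu_{4/N}(A)\leq\|A_k\|\leq4N(3N^2)^{2N},
\end{equation*}
and the same holds for $B$. Hence $\log^+\mu_u\leq Cu^{-1}\log(2/u)$ on $(0,1)$ for each of $A$, $B$, and $BA$. This gives the claim about moments.

Finally, suppose that (b) holds for $X=BA$. Choose a projection $p$ with $\tau(p)>2/3$ whose range lies both in the subspace from (b) and in a bounded spectral subspace of $\Lambda$. By the uniform boundedness principle, there are $C$ and $\rho$ such that $\|X^np\|\leq C\rho^n$ for all $n\geq0$. Fix an integer $m>2\rho$, and let
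\begin{equation*}
Z_n=\sum_{j\geq0}\binom{-n}{j}m^{-n-j}X^jp.
\end{equation*}
Then $\|Z_n\|\leq C(m-\rho)^{-n}$ and $(X+m)^nZ_n=p$. From $XB=B(X+1)$ we get $X^nB^m=B^m(X+m)^n$, and therefore $B^mp=X^nB^mZ_n$. So
\begin{equation*}
\mu_{1/2}(B^mp)\leq\mu_{1/3}(X^n)\,\mu_{1/6}(B^m)\,\|Z_n\|\leq C'\left(\frac\rho{m-\rho}\right)^n\rightarrow0.
\end{equation*}
This is impossible, because $B$ is injective and $\rank(B^mp)=\tau(p)>1/2$. QED.

\section{A relation with the mean theorems\label{section_relation}}

In this section we derive the conjectures (\ref{conj_au}) and (\ref{conj_growth}). The setting of \citep{bhl} is the case $\beta=2$ of the following theorem.

\begin{theorem}
\label{theorem_bhl}Suppose that $X(\omega)$ has a $\tau$-measurable inverse, and that $\E\|\log|X|\|_{L^\beta(\tau)}<\infty$ for some $\beta\in[1,\infty)$. Then, for almost every $\omega$, the operators $n^{-1}\log|\Pi_n|$ converge almost uniformly to a self-adjoint operator $h$, and (\ref{conj_growth}) holds for all non-zero $\xi$ in an essentially dense subspace of $\Hil$.
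\end{theorem}

\textbf{Remark:} Almost uniform convergence implies convergence in measure, so for $\beta=2$ the operator $e^h$ is the limit operator of \citep{bhl}.

\bigskip

\textbf{Proof:} By H\"older's inequality, $K_t(X)\leq t^{1-1/\beta}\|\log|X|\|_{L^\beta(\tau)}$. Hence $X$ is log-integrable. Since $f(t)\leq\E K_t(X)/t$, we also have $\kappa\leq0$, and so the function $\log^+$ is admissible.

The same is true for $X^\sharp=(X^*)^{-1}$. We mark all objects associated with it by $\sharp$. Its products are $\Pi_n^\sharp=(\Pi_n^*)^{-1}$, and $|\Pi_n^\sharp|=|\Pi_n|^{-1}$. Therefore
\begin{equation*}
n^{-1}\log|\Pi_n|=\log^+|\Pi_n|^{1/n}-\log^+|\Pi_n^\sharp|^{1/n}.
\end{equation*}
Let $p$ and $p^\sharp$ be the projections from the proof of Theorem \ref{theorem_main}. On the range of $p\wedge p^\sharp$, this expression converges in norm to $h=\log^+\Lambda-\log^+\Lambda^\sharp$. This proves the first claim.

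Let $s\in\Sigma$ and $\sigma\in\Sigma^\sharp$ be positive. The projections $Q_s$ and $Q_\sigma^\sharp$ are orthogonal, since they are strong limits of orthogonal spectral projections of $|\Pi_n|$. It follows that
\begin{equation*}
Q_s=1_{(s,\infty)}(h),\qquad Q_\sigma^\sharp=1_{(-\infty,-\sigma)}(h).
\end{equation*}
Take a non-zero $\xi$ in the range of $p\wedge p^\sharp$, and put $\lambda_n=n^{-1}\log\|\Pi_n\xi\|$. The right side of (\ref{conj_growth}) is the maximum $\lambda$ of the support of the spectral measure of $h$ at $\xi$. We saw in the proof of Theorem \ref{theorem_main} that $\lambda>s$ implies $\liminf\lambda_n\geq s$, and that $\lambda<s$ implies $\limsup\lambda_n\leq s$.

We need the same implications at the negative levels. If $\lambda>-\sigma$, then $P_\sigma^\sharp\xi\neq0$. Since $\|\Pi_n\xi\|\geq e^{-n\sigma}\|P_\sigma^{\sharp(n)}\xi\|$, we get $\liminf\lambda_n\geq-\sigma$. If $\lambda<-\sigma$, then $\xi=Q_\sigma^\sharp\xi=q_\sigma^\sharp\xi$ by (\ref{good_projection}). By the definition of a fast projection,
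\begin{equation*}
\Pi_nq_\sigma^\sharp=\Pi_n(\Pi_n^\sharp)^*W_n=W_n,
\end{equation*}
and so $\limsup\lambda_n\leq-\sigma$. The levels $s$ and $-\sigma$ are dense in the real line, and hence $\lambda_n\rightarrow\lambda$. An essentially dense subspace is assembled as before. QED.

\bigskip

In the following corollaries we assume that $\tau(1)=1$ and that $X$ is a non-random operator with $\tau(\log^+|X|)<\infty$.

\begin{corollary}
\label{corollary_hs}The operators $|X^n|^{1/n}$ converge almost uniformly to an operator $\Lambda$. For every $r\geq0$, the range of $1_{[0,r]}(\Lambda)$ is the closure of the set of vectors $\xi$ that lie in the domains of all $X^n$ and satisfy $\limsup\|X^n\xi\|^{1/n}\leq r$.
\end{corollary}

\textbf{Proof:} Apply Theorem \ref{theorem_main} to a one-point space $\Omega$. By (\ref{lower_bound}), the set in question lies in the range of $1_{[0,r]}(\Lambda)$. By (b), it contains the range of $p\wedge1_{[0,r]}(\Lambda)$ for projections $p$ with arbitrarily small $\tau(1-p)$. QED.

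\bigskip

\textbf{Remark:} For bounded $X$, strong convergence is Theorem 8.1 of \citep{hs09}, where $1_{[0,r]}(\Lambda)$ is identified with the Haagerup-Schultz projection for the disc of radius $r$. That proof relies on free probability. The subspace is described there through sequences $\xi_n\rightarrow\xi$ with $\limsup\|X^n\xi_n\|^{1/n}\leq r$, and the corollary shows that constant sequences already give a dense subset. Haagerup-Schultz projections for unbounded operators were constructed in \citep{dsz}.

The underlying dynamics can also be non-commutative.

\begin{corollary}
\label{corollary_automorphism}If $\alpha$ is a trace-preserving automorphism of $\M$, then the operators $|\alpha^{n-1}(X)\cdots\alpha(X)X|^{1/n}$ converge almost uniformly.
\end{corollary}

\textbf{Proof:} In the crossed product of $\M$ by $\alpha$, let $u$ be the unitary with $u^*au=\alpha(a)$. Then $(uX)^n=u^n\alpha^{n-1}(X)\cdots X$. By Corollary \ref{corollary_hs}, our sequence converges almost uniformly in the crossed product. Its limit is affiliated with $\M$, as are the differences $Z_n$ between the terms and the limit. Suppose that $\|Z_np\|\rightarrow0$, and let $y$ be the conditional expectation of $p$ onto $\M$. Truncating $Z_n$ on the left by spectral projections, we see that $\|Z_ny\|\leq\|Z_np\|$. So the projection $p'=1_{(1/2,1]}(y)\in\M$ satisfies $\tau(1-p')\leq2\tau(1-p)$ and $\|Z_np'\|\rightarrow0$. QED.

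\section{Conclusion\label{section_conclusion}}

We close by comparing our exponents with those in \citep{kargin}. Let $X_i$, $i\in\mathbb Z$, be free copies of an operator $X$ with $\tau(\log^+|X|)<\infty$. The shift of the indices is a trace-preserving automorphism of the free product. By Corollary \ref{corollary_automorphism},
\begin{equation*}
|X_n\cdots X_1|^{1/n}\rightarrow\Lambda\quad\text{almost uniformly.}
\end{equation*}
This is a strong law of large numbers for free products. The corresponding convergence in distribution was proved by Tucci \citep{tucci} for bounded operators and by Haagerup and M\"oller \citep{haagerup_moller} in general. They showed that the limit law has quantiles $\mu_t(\Lambda)=S_{X^*X}(-t)^{-1/2}$ for $0<t<\rank X$, where $S_{X^*X}$ is the $S$-transform of $X^*X$. In our notation, this means that
\begin{equation*}
f(t)=-\frac12\log S_{X^*X}(-t),\qquad0<t<\rank X.
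\end{equation*}
This is Kargin's formula. Thus, on this interval, the exponents defined through a free projection coincide with those defined through the most expanded volumes, and they are the growth rates of individual vectors.

\end{document}
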